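\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\g}{\mathfrak g}
\newcommand{\tor}{\mathfrak t}
\newcommand{\A}{\mathbb A}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\m}{\mathbf m}
\newcommand{\pa}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lo}{lo}
\DeclareMathOperator{\hi}{hi}
\DeclareMathOperator{\Lo}{Lo}
\DeclareMathOperator{\Hi}{Hi}

\begin{document}

\title[Lax operator algebras and the Sarnak--Xue conjectures]
{Lax operator algebras and the Sarnak--Xue conjectures over function fields}
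\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Sarnak--Xue conjectures on lattice points and on cuspidal multiplicities are proved for the principal congruence subgroups of all split simply connected simple groups of rank at least two over function fields of sufficiently large characteristic.
\end{abstract}
\keywords{Lax operator algebra, Tyurin data, Hecke modification, density hypothesis}
\maketitle
\tableofcontents

\section{Introduction}

The Sarnak--Xue conjectures were stated in \cite{SX} for arithmetic lattices of real rank one. Their forms for higher rank and for non-archimedean groups, together with their consequences, are discussed in \cite{GK}.

The conjectures concern congruence subgroups $\Gamma(N)$, of index $V_N$, in an arithmetic lattice. The first says that a ball of volume $B$ contains $O((BV_N)^\varepsilon(B/V_N+B^{1/2}))$ points of $\Gamma(N)$. The second says that a unitary representation $\pi$, whose matrix coefficients have integrability exponent $p(\pi)$, occurs in the spectrum of $\Gamma(N)$ with multiplicity $O(V_N^{2/p(\pi)+\varepsilon})$. They replace the Ramanujan conjecture, which fails for general groups \cite{HPS}.

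Over number fields, the cocompact arithmetic lattices in $SL_2(\mathbb R)$ and $SL_2(\mathbb C)$ are treated in \cite{SX}. For $SL_n(\mathbb Z)$ the spherical density bound and the counting bound are obtained in \cite{AB,JK,ABN}. There are results for $Sp_4$ and $SO_5$ in \cite{As,EGG}; see also \cite{Lu} for real groups. Over function fields, cusp forms on $GL_n$ are tempered \cite{LL}. For other split groups the possible exponents are described by the Ramanujan--Arthur decomposition \cite{GLR,OA}, which does not say how often they occur. As far as we know, both conjectures were open for general split groups over function fields, in particular for the exceptional ones.

We prove them for all split simply connected simple groups of rank at least two, for every function field whose characteristic exceeds a constant depending only on the group, and for all levels. The multiplicities are those in the cuspidal spectrum. The factors with exponent $\varepsilon$ become powers of logarithms, and for spherical representations we save a power of $V_N$ over the conjectured bound.

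The proof uses the local structure of Lax operator algebras. They originate in \cite{Kr,KS}, reached an exceptional Lie algebra, $G_2$, in \cite{Sh1}, and were put in a form valid for all types in \cite{Sh2}. What we take from \cite{Sh1} is a system of conditions on Laurent coefficients at Tyurin points which respects the commutator and can be counted by the Riemann--Roch theorem. We regard a lattice point as an isomorphism between two bundles given by Tyurin data. Its deformations are operators with conditions of the same kind, and their commutators restrict the Tyurin data. This bounds the dimension of the variety of lattice points. Passing from dimension to cardinality costs an exponential factor, and we recover it by letting the Tyurin points move.

In Section~\ref{S:filt} we state an inequality for filtrations of a simple Lie algebra (Theorem~\ref{T:filt}).

In Section~\ref{S:M} we attach a sheaf of $M$-operators to Tyurin data and bound the locus where it has many sections (Theorem~\ref{T:codim}).

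In Section~\ref{S:count} this is turned into a count of rational automorphisms of a bundle (Theorems~\ref{T:dim} and~\ref{T:count}).

In Section~\ref{S:spec} the count is used to bound the non-tempered part of the spectral measure (Theorem~\ref{T:spec}).

In Section~\ref{S:SX} we formulate and prove the main result, Theorem~\ref{T:main}. Section~\ref{S:concl} contains remarks. The calculations with root systems and three auxiliary lemmas are left to the Appendices.

Several ideas are borrowed. The commutator plays the role of the Petri map of Brill--Noether theory \cite{ACGH}. Amplification comes from \cite{IS}, and the passage from lattice points to multiplicities from \cite{SX,GK}. The closest work in method is \cite{ST}. There the geometry of Hecke correspondences, the trace formula and the independence of the place used in Lemma~\ref{L:place} are combined to prove temperedness in certain families.

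\section{Filtrations of a simple Lie algebra}\label{S:filt}

Throughout, $G$ is a split simply connected almost simple group of rank $r$ and dimension $D$, with a maximal torus and a Borel subgroup $T\subset B$. We write $\Delta$ for the root system, $\theta$ for the highest root and $\rho$ for the half-sum of positive roots. A coweight is an element of $X_*(T)$, and $\lambda^*=-w_0\lambda$. For real $x$ put $x_+=\max(x,0)$ and $x_-=\max(-x,0)$.

Let $\kappa$ be an algebraically closed field whose characteristic is either $0$, or very good for $G$ and greater than $3$. The Lie algebra $\g$ of $G$ over $\kappa$ has a nondegenerate invariant form $(\,,)$. Take a basis $v_1,\dots,v_D$ of $\g$, the dual basis $v^1,\dots,v^D$, and integers $b_1,\dots,b_D$. Put
\begin{equation}\label{E:Phi}
 \Phi=\sum_{u\ge0}\dim\operatorname{span}\{[v_i,v^j]\ :\ b_i-b_j>u\}.
\end{equation}

\begin{theorem}\label{T:filt}
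For every integer $n$,
\[
 \Phi\ge\min\Big\{\sum_j(b_j-n)_+,\ \sum_j(b_j-n)_-\Big\}.
\]
\end{theorem}

The proof is in Appendix~\ref{A:filt} and has three steps. The number $\Phi$ depends only on a filtration of $\g$, which can be degenerated to a $B$-stable one. Commutators with root vectors then reduce the question to the induced filtration of the Cartan subalgebra. What remains is an inequality for two orthogonal subspaces of that subalgebra.

\section{Tyurin data and $M$-operators}\label{S:M}

Let $X$ be a smooth connected projective curve of genus $g$ over $\kappa$, with canonical bundle $\Omega$. Let $N$ be an effective divisor of degree $m$, and $E$ a $G$-bundle. Put $a(E)=h^0(\ad E)$. The sheaves below are regarded as lattices in the generic fibre of $\ad E$.

Near a point $P$ choose a coordinate $z$ and a formal trivialization of $E$. A \emph{modification} of $E$ at $P$ of type $\lambda$, where $\lambda$ is a dominant coweight, is a coset $uz^\lambda G(\kappa[[z]])$ with $u\in G(\kappa[[z]])$. It defines a new bundle, identified with $E$ outside $P$. The adjoint bundle of the latter is given at $P$ by the Lie algebra
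\[
 \mathcal L_P=\Ad(uz^\lambda)\,\g[[z]].
\]
If $\g=\bigoplus\g_i$ is the grading defined by $\lambda$, then for $u=1$ this is the set of series $\sum L_jz^j$ with $L_j\in\bigoplus_{i\le j}\g_i$. These are the local conditions of a Lax operator algebra \cite{Sh2}. The conditions of \cite{Sh1} correspond to $G_2$ and $\lambda=\theta^\vee$.

Fix nonzero dominant coweights $\lambda_1,\dots,\lambda_s$. \emph{Tyurin data} $y$ consist of distinct points $P_1,\dots,P_s$ outside $N$ and a modification of type $\lambda_i$ at each $P_i$. Let $E_y$ be the resulting bundle. We consider two smooth irreducible varieties $H$ of Tyurin data. In the \emph{fixed} case the $P_i$ are prescribed. In the \emph{moving} case they vary, and we assume that each $\lambda_i$ has nonzero image in $\tor=\operatorname{Lie}T$.

The sheaf $M_y$ of \emph{$M$-operators} equals $\ad E$ outside the $P_i$. At $P_i$ it consists of those $\xi\in\g((z))$ whose infinitesimal action on $y$ is tangent to $H$. Differentiating $u\,(z-z(P_i))^{\lambda_i}$ gives its completed stalk:
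\begin{equation}\label{E:M}
 \begin{aligned}
 &\g[[z]]+\mathcal L_{P_i}&&\text{in the fixed case},\\
 &\g[[z]]+\mathcal L_{P_i}+\kappa\, z^{-1}\Ad(u)\lambda_i&&\text{in the moving case}.
 \end{aligned}
\end{equation}
The element $z^{-1}\Ad(u)\lambda_i$ does not lie in $\g[[z]]+\mathcal L_{P_i}$. Since $\deg\ad E=0$, the degree of $M_y$ equals $d=\dim H$. This number is $\sum_i\pa{2\rho}{\lambda_i}$ in the fixed case, and $\sum_i(\pa{2\rho}{\lambda_i}+1)$ in the moving case.

\begin{theorem}\label{T:codim}
Let $Z\subset H$ be an irreducible subvariety, and let $j$ be the generic value of $h^0(M_y(-N))$ on $Z$. Then
\[
 \dim Z+j\le\max(d,\,2d-mD)+a(E)+c_1,
\]
where $c_1$ depends only on $D$ and $g$.
\end{theorem}

\begin{proof}
We must show that $j\le\codim Z+(d-mD)_++a(E)+c_1$. Intersecting $Z$ with a suitable fibre, we may fix the points $P_i$ without increasing the codimension or changing $j$. The modifications at these points form one orbit of the jet group $J=G(\kappa[z]/z^n)^s$, for $n$ large. So we may pull $Z$ back to $J$. The sheaves of the family are then obtained from one of them by applying $\Ad(u)$, $u\in J$, at the $P_i$.

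Choose a point $o$ different from the $P_i$. Shrink $Z$ so that it is smooth and $h^0(M(bo))$ is constant on it for every $b\in\mathbb Z$; only finitely many $b$ impose a condition. Fix a point of $Z$ and let $M$ be its sheaf.

\emph{Step 1: commutators are conormal to $Z$.} Let
\[
 \xi\in H^0(M(bo)),\qquad \varphi\in H^0(M^*\otimes\Omega(-bo)).
\]
Represent a tangent vector to $Z$ by elements $Y_i\in\g[[z]]$. By constancy of $h^0$, the section $\xi$ extends to $\xi+\epsilon\xi'$ along this vector. This means that $\xi'$ is a section of $\ad E(bo)$ outside the $P_i$, and that $\xi'-[Y_i,\xi]$ lies in $M$ at $P_i$. The 1-form $(\xi',\varphi)$ is thus regular outside the $P_i$, and the residue theorem gives
\[
 \sum_i\res_{P_i}(Y_i,[\xi,\varphi])=0.
\]
Let $\Pi$ be the $\kappa$-span of all these commutators, for all $b$. Its elements are sections of $\ad E\otimes\Omega$ with poles only at the $P_i$. Such a section gives the zero functional on $\operatorname{Lie}J$ only if it has no poles. Hence
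\begin{equation}\label{E:petri}
 \dim\Pi\le\codim Z+h^0(\ad E\otimes\Omega)=\codim Z+a(E)+(g-1)D.
\end{equation}

\emph{Step 2: a reduced basis of $M$.} Let $b_i$ be the largest $b$ such that $H^0(M(-bo))$ spans a subspace of dimension at least $i$ in the generic fibre. Choose a basis $v_1,\dots,v_D$ of the generic fibre with $v_i\in H^0(M(-b_io))$. The sections of $M(-bo)$ lie in a subbundle of rank $\#\{i:b_i\ge b\}$, and this rank bounds $h^0(M(-bo))-h^0(M(-(b+1)o))$. So $h^0(M(-bo))\le\sum_i(b_i-b+1)_+$. For $b\ll0$ the Riemann--Roch theorem now gives $0\le d-\sum b_i\le gD$. Therefore
\[
 \bigoplus_i\cO(b_io)\,v_i\subset M\subset\bigoplus_i\cO(b_io+Q)\,v_i,
\]
where the first inclusion has colength at most $gD$, and $Q$ is an effective divisor of degree at most $gD$. In particular
\begin{equation}\label{E:j}
 j\le\sum_i(b_i-m+1)_++gD.
\end{equation}

\emph{Step 3: the size of $\Pi$.} Take $\xi=v_i$ and $\varphi=\omega v^l$, where $\omega\in H^0(\Omega((b_i-b_l)o-Q))$. This pair is allowed in Step~1. So $\Pi$ contains a space of multiples of $[v_i,v^l]$ of dimension at least $b_i-b_l-gD-1$, if this commutator is nonzero.

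Run through the pairs $(i,l)$ with $b_i>b_l$ in order of decreasing $b_i-b_l$. Keep a pair if its commutator is independent over $\kappa(X)$ of those kept earlier. At most $D$ pairs are kept, and their differences $b_i-b_l$ add up to the number $\Phi$ of \eqref{E:Phi}. Thus
\begin{equation}\label{E:Pi}
 \dim\Pi\ge\Phi-D(gD+1).
\end{equation}

Apply Theorem~\ref{T:filt} over the algebraic closure of $\kappa(X)$, with $n=m-1$. The first sum in that theorem exceeds the second by $\sum b_i-(m-1)D\le d-mD+D$. Hence
\[
 \sum_i(b_i-m+1)_+\le\Phi+(d-mD)_++D.
\]
Together with \eqref{E:petri}, \eqref{E:j} and \eqref{E:Pi} this proves the theorem.
\end{proof}

\section{Rational automorphisms of a bundle}\label{S:count}

Let $H,H'$ be two varieties of Tyurin data, of dimensions $d,d'$. Let $W$ be the variety of triples $(y,y',\gamma)$, where $y\in H$, $y'\in H'$, and $\gamma\colon E_{y'}\to E_y$ is an isomorphism equal to the identity over the subscheme $N$.

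\begin{theorem}\label{T:dim}
We have
\[
 \dim W\le\tfrac12\max(d,2d-mD)+\tfrac12\max(d',2d'-mD)+a(E)+c_1.
\]
\end{theorem}

\begin{proof}
Regard $\gamma$ as a rational automorphism of $E$, so that $y'=\gamma^{-1}y$. Deform $(y',\gamma)$ to first order with $y$ fixed, and write $\gamma_\epsilon^{-1}=(1+\epsilon\xi)\gamma^{-1}$. Then $y'_\epsilon=(1+\epsilon\xi)y'$, so $\xi\in H^0(M_{y'}(-N))$. The section $\xi$ determines the deformation, since by \eqref{E:M} it determines the displacements of the points. So the fibre of $W\to H$ has dimension at most $h^0(M_{y'}(-N))$ at our triple. The same holds with $y$ and $y'$ exchanged.

Let $W_0$ be a component of $W$, and $Z,Z'$ the closures of its images in $H,H'$. Let $j,j'$ be the generic values of $h^0$ on them. We have shown that $\dim W_0\le\dim Z+j'$ and $\dim W_0\le\dim Z'+j$. Add these inequalities and apply Theorem~\ref{T:codim} to $Z$ and to $Z'$.
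\end{proof}

From now on $X$ is a geometrically connected curve over $\Fq$, with function field $F$, and $N$ and $E$ are defined over $\Fq$. Constants called $c$ or $C$ depend only on $G$, unless stated otherwise. Constants implied by $\ll$ and $O(\cdot)$ may also depend on $X$, but never on $N$ or $E$.

A reduction of $E$ to $B$ gives a line bundle $L_\beta$ for each root $\beta$. By Harder's reduction theory \cite{Ha}, there is $c_0=c_0(X,G)\ge0$ such that every generically trivial $E$ has a reduction with $\deg L_\alpha\ge-c_0$ for all simple $\alpha$. Call $E$ \emph{bounded} if it has a reduction with
\[
 -c_0\le\deg L_\alpha\le2m\qquad\text{for all simple }\alpha.
\]
The trivial bundle is bounded.

Consider the rational automorphisms $\gamma$ of $E$ over $\Fq$ which are regular along $N$ and equal to the identity over $N$. At each place $w$, such a $\gamma$ has a \emph{type}, the dominant coweight in its Cartan decomposition. Let $n_E(w,\lambda)$ be the number of $\gamma$ that have type $\lambda$ at $w$ and are regular elsewhere. For $w\ne w'$ define $n_E(w,\lambda;w',\lambda')$ in the same way.

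\begin{theorem}\label{T:count}
Fix an integer $\ell$ smaller than the characteristic. There is a constant $C=C(G,\ell)$ such that the following holds for bounded $E$ and places $w,w'$ of degree $k$ outside $N$.
\begin{itemize}
\item[$1^\circ$] If $\pa{2\rho}{\lambda}\le2\ell$ and $k\ell\le mD$, then
\[
 n_E(w,\lambda)\ll C^mq^{a(E)}q^{k\pa\rho\lambda}.
\]
\item[$2^\circ$] If $0<\pa{2\rho}{\lambda},\pa{2\rho}{\lambda'}\le\ell$ and $k(\ell+1)\le mD$, then
\[
 \sum_{w\ne w'}n_E(w,\lambda;w',\lambda')\ll C^mq^{a(E)}q^{k(\pa\rho\lambda+\pa\rho{\lambda'}+1)}.
\]
\end{itemize}
\end{theorem}

\begin{proof}
We use the following consequence of B\'ezout's inequality \cite{He,LR}. If $U$ is an open subset of an algebraic set in $\overline{\mathbb F}_q^{\,n}$ defined by polynomials of degree at most $e$, then $U$ has at most $e^nq^{\dim U}$ points in $\Fq^n$.

Embed $G$ in the product of the algebras $\End V_i$, where $V_i$ is the Weyl module with the fundamental highest weight $\omega_i$. The image is defined by equations of degree at most $c$. An element has type $\lambda$ exactly when its pole in $V_i$ has order $n_i=\pa{\omega_i}{\lambda^*}$ for every $i$. Let $\mathcal V_i$ be the vector bundles associated with $E$.

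We prove $2^\circ$ first. Fix line bundles $L,L'$ of degree $k$; there are $O(1)$ choices. Take as variables
\[
 f\in H^0(L),\quad f'\in H^0(L'),\quad
 \Gamma_i\in H^0\big(\End\mathcal V_i\otimes L^{n_i}\otimes L'^{\,n_i'}\big).
\]
Since $E$ is bounded and $k\le mD$, there are at most $cm+O(1)$ coordinates. Here $c$ depends also on $\ell$. Require that $\gamma=(\Gamma_i/f^{n_i}f'^{\,n_i'})_i$ lie in $G$ in a generic trivialization, and be the identity over $N$. After clearing denominators, these are equations of degree at most $c$ in the coordinates.

Let $U$ be the open part of their zero set on which $f,f'$ have simple zeros, disjoint from each other and from $N$, and no $\Gamma_i$ vanishes at any of these zeros. Every triple $(w,w',\gamma)$ to be counted gives an $\Fq$-point of $U$ for some $L,L'$.

Given a geometric point of $U$, order the zeros of $f$ and of $f'$. Let $y$ be the modification defined by $\gamma$ at the zeros of $f$. Then $y'=\gamma^{-1}y$ is a modification of type $\lambda'^*$ at the zeros of $f'$. We get a point of the variety $W$ for moving Tyurin data, with
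\[
 d=k(\pa{2\rho}\lambda+1)\le mD,\qquad d'=k(\pa{2\rho}{\lambda'}+1)\le mD.
\]
The types are nonzero in $\tor$, because $2\rho$ takes nonzero values on them modulo the characteristic. The point of $W$ determines the point of $U$ up to scaling $f$ and $f'$. By Theorem~\ref{T:dim}, $\dim U\le(d+d')/2+a(E)+c_1+2$. This proves $2^\circ$.

For $1^\circ$ the variables are $\gamma|_{V_i}\in H^0(\End\mathcal V_i(n_iw))$, and $U$ is the open set where the type is $\lambda$ at all $k$ geometric points over $w$. Divide these points into groups of $\lfloor k/2\rfloor$ and $\lceil k/2\rceil$ points, and define $y,y'$ as before. Now the Tyurin data are fixed, $d+d'=k\pa{2\rho}\lambda$, and $d,d'\le mD+O(1)$. Theorem~\ref{T:dim} gives $\dim U\le k\pa\rho\lambda+a(E)+O(1)$. For $\lambda=0$ we use empty Tyurin data.
\end{proof}

\section{The non-tempered spectrum}\label{S:spec}

Assume from now on that $r\ge2$. Let $K=\prod K_w$ be the standard maximal compact subgroup of $G(\A)$, where $\A$ is the ring of adeles of $F$. Let $K(N)$ be its principal congruence subgroup, and $V_N=[K:K(N)]$. The order formula for finite Chevalley groups gives $q^{mD}\ll V_N\le q^{mD}$. We normalize $\vol K(N)=1$, and $\vol K_w=1$ for $w$ outside $N$.

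Let $\cH_w$ be the spherical Hecke algebra at $w$, let $q_w=q^{\deg w}$, and let $\varpi$ be a uniformizer. The Satake transform $f\mapsto\hat f$ identifies $\cH_w$ with the Weyl-invariant functions on the dual torus $\hat T$. For a Weyl orbit $s_w$ in $\hat T(\mathbb C)$, let $\nu(s_w)$ be the dominant real weight $\log_{q_w}|s_w|$. Put
\[
 \sigma_i(s_w)=\frac{\pa{\nu(s_w)}{\omega_i^\vee}}{\pa\rho{\omega_i^\vee}},\qquad
 \sigma(s_w)=\max_i\sigma_i(s_w).
\]
Tempered representations have $\sigma=0$, and the trivial one has $\sigma=1$. Write $|\lambda|=\deg w\cdot\pa{2\rho}\lambda$. We need the following standard estimates \cite{Ma}, in which $\phi_{s_w}$ is the zonal spherical function:
\begin{gather}
 q^{|\lambda|}\le\vol(K_w\varpi^\lambda K_w)\le c\,q^{|\lambda|},\label{E:vol}\\
 |f(\varpi^\lambda)|\le q^{-|\lambda|/2}\max_{\sigma(s_w)=0}|\hat f(s_w)|\qquad(f\in\cH_w),\label{E:planch}\\
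 |\phi_{s_w}(\varpi^\lambda)|\ll_w(1+|\lambda|)^c\,q^{-(1-\sigma(s_w))|\lambda|/2}.\label{E:sph}
\end{gather}
The second follows from the first and the Plancherel formula.

The algebras $\cH_w$, for $w$ outside $N$, act on $L^2(G(F)\backslash G(\A)/K(N))$ by commuting normal operators. An element $x\in G(\A)$ defines a bundle $E_x$, and a vector which represents evaluation at $x$. Let $\m_x$ be the spectral measure of this vector, on the space of collections $s=(s_w)$. For $f\in\bigotimes\cH_w$, extended by the characteristic function of $K(N)$ at the places of $N$, we have
\begin{equation}\label{E:pretrace}
 \int\hat f\,d\m_x=\sum_{\gamma\in G(F)}f(x^{-1}\gamma x).
\end{equation}
For the characteristic function of $K_w\varpi^\lambda K_w$ the right side is $n_{E_x}(w,\lambda)$, and similarly for two places. The total mass of $\m_x$ is at most $|\Aut E_x|$, where automorphisms are taken over $\Fq$. The constant functions contribute an atom of mass $\ll q^{-mD}$. Let $\m^0_x$ be the contribution of their orthogonal complement.

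\begin{theorem}\label{T:spec}
There are positive constants $p_0,c_2,\delta_1$, depending only on $G$, with the following property. Suppose that $\operatorname{char}F\ge p_0$, that $m$ is large in terms of $X$ and $G$, and that $E_x$ is bounded. Then for every place $v$ outside $N$ and all $t\ge c_2/m$,
\[
 \m^0_x\{s:\sigma(s_v)\ge t\}\ll q^{a(E_x)}\,q^{-(t+\delta_1)mD}.
\]
\end{theorem}

Two lemmas are needed. They are proved in Appendix~\ref{A:lemmas}.

\begin{lemma}\label{L:amp}
There are positive integers $\ell_1,\dots,\ell_r$ and a constant $c\ge1$, depending only on $G$, and self-adjoint elements $f_{w,i}\in\cH_w$, such that:
\begin{itemize}
\item[$1^\circ$] $f_{w,i}$ is supported on types with $\pa{2\rho}\lambda\le\ell_i$, and $|\hat f_{w,i}|\le c$ on the set $\sigma=0$;
\item[$2^\circ$] $\hat f_{w,i}(s_w)\ge c^{-1}q_w^{\sigma_i(s_w)\ell_i/2}$ whenever $s_w$ defines a $*$-character of $\cH_w$.
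\end{itemize}
\end{lemma}

\begin{lemma}\label{L:place}
For $\m_x^0$-almost all $s$:
\begin{itemize}
\item[$1^\circ$] $\nu(s_w)$ is the same for all $w$ outside $N$;
\item[$2^\circ$] $\sigma(s_w)\le1-\eta$, where $\eta=1/|\Delta^+|$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T:spec}]
By Lemma~\ref{L:place} we may write $\sigma_i(s)$ without naming the place, and assume $t\le1-\eta$. It suffices to bound the measure of $\{\sigma_i\ge t\}$ for each $i$. Put $\ell=\max_i\ell_i$. Take $p_0>\ell$ so large that the characteristic is also allowed in Section~\ref{S:filt}.

Let $k=\lfloor mD/(\ell_i+1)\rfloor$, and let $\mathcal W$ be the set of places of degree $k$ outside $N$. For large $m$ we have $q^k/2k\le|\mathcal W|\le q^k$. Define
\[
 f_w=f_{w,i}-f_{w,i}(1)\,1_{K_w},\qquad A=\sum_{w\in\mathcal W}f_w .
\]
By \eqref{E:planch}, $|f_{w,i}(1)|\le c$. Choose $c_2$ so that $t\ge c_2/m$ implies $q^{kt\ell_i/2}\ge2c^2$. By Lemma~\ref{L:amp}, almost everywhere on $\{\sigma_i\ge t\}$,
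\begin{equation}\label{E:big}
 \hat A\ge(2c)^{-1}|\mathcal W|\,q^{kt\ell_i/2}.
\end{equation}

Now apply \eqref{E:pretrace} to $A^2$. In a term $f_wf_{w'}$ with $w\ne w'$, only pairs of nonzero types $\lambda,\lambda'$ occur. By \eqref{E:planch} their coefficients are $\ll q^{-k(\pa\rho\lambda+\pa\rho{\lambda'})}$. Theorem~\ref{T:count}$\,2^\circ$, with $\ell_i$ in place of $\ell$, bounds the sum of all these terms by $\ll C^mq^{a(E_x)}q^k$.

A term $f_w*f_w$ is supported on types with $\pa{2\rho}\lambda\le2\ell_i$, and its coefficients are $\ll q^{-k\pa\rho\lambda}$. By Theorem~\ref{T:count}$\,1^\circ$ it contributes $\ll C^mq^{a(E_x)}$, and there are at most $q^k$ such terms. Thus
\[
 \int\hat A^2\,d\m_x\ll C^mq^{a(E_x)}q^k .
\]
Comparing with \eqref{E:big}, we get
\[
 \m_x^0\{\sigma_i\ge t\}\ll m^2C^mq^{a(E_x)}q^{-k-kt\ell_i}.
\]
Put $\delta_1=\eta/(2\ell+2)$. Then
\[
 k+kt\ell_i=tk(\ell_i+1)+(1-t)k\ge(t+2\delta_1)mD-O(1).
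\]
Finally, enlarge $p_0$ so that $q\ge p_0$ implies $q^{\delta_1D}\ge2C$. Then $m^2C^m\ll q^{\delta_1mD}$, and the theorem follows.
\end{proof}

\section{The Sarnak--Xue conjectures}\label{S:SX}

Fix a place $v$. Implied constants may now depend on it. Let $\Gamma$ be the group of points of $G$ over the ring of functions regular outside $v$. It is a non-uniform lattice in $G(F_v)$. For $N$ prime to $v$ let $\Gamma(N)$ be the principal congruence subgroup. By strong approximation its index is $V_N$.

For $\gamma$ of type $\lambda$ at $v$ put $|\gamma|=|\lambda|$. By \eqref{E:vol}, the ball of radius $R$ has volume $q^R$ up to a factor polynomial in $R$.

For an irreducible unitary representation $\pi$ of $G(F_v)$, let $p(\pi)$ be the infimum of those $p\ge2$ for which its smooth matrix coefficients lie in $L^p$. Let $m(\pi,N)$ be its multiplicity in the cuspidal part of $L^2(\Gamma(N)\backslash G(F_v))$. Let $K_v(n)$ be the $n$-th congruence subgroup of $K_v$.

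\begin{theorem}\label{T:main}
Let $G$ have rank at least two. There are positive constants $p_0,c,\delta$, depending only on $G$, such that the following holds if $\operatorname{char}F\ge p_0$, for all $N$ prime to $v$.
\begin{itemize}
\item[$1^\circ$] For all $R\ge0$,
\[
 \#\{\gamma\in\Gamma(N):|\gamma|\le R\}\ll(1+R)^c\big(q^R/V_N+q^{R/2}\big).
\]
\item[$2^\circ$] For all $n\ge1$ and $p>2$,
\[
 \sum_{\pi^{K_v(n)}\ne0,\ p(\pi)\ge p}m(\pi,N)\ll_n(1+\deg N)^c\,V_N^{2/p}.
\]
\item[$3^\circ$] For all $p>2$,
\[
 \sum_{\pi^{K_v}\ne0,\ p(\pi)\ge p}m(\pi,N)\ll_pV_N^{2/p-\delta}.
\]
\end{itemize}
\end{theorem}

To control the cusp we use one more lemma, also proved in Appendix~\ref{A:lemmas}.

\begin{lemma}\label{L:red}
\begin{itemize}
\item[]
\item[$1^\circ$] There are $\ll(1+m)^r$ bounded bundles, and each satisfies $q^{a(E)}\ll|\Aut E|$.
\item[$2^\circ$] Let $m$ be large in terms of $X,G,v,n$. Then a cusp form invariant under $K(N+nv)$ vanishes at $x$ unless $E_x$ is bounded.
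\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T:main}]
We may assume that $m$ is large. Indeed, there are finitely many $N$ of bounded degree. For them $1^\circ$ follows from \eqref{E:vol}, and $2^\circ$, $3^\circ$ from the finite dimensionality of spaces of cusp forms \cite{Ha}.

\emph{Proof of $1^\circ$.} Let $E=E_x$ be bounded. We claim that
\begin{equation}\label{E:moment}
 \int q^{\sigma mD}\,d\m^0_x\ll|\Aut E|.
\end{equation}
On the set $\sigma\le c_2/m$ the integrand is $O(1)$, and the total mass is at most $|\Aut E|$. Cover the remaining values of $\sigma$ by at most $m$ intervals of length $1/m$. By Theorem~\ref{T:spec} each contributes $\ll q^{a(E)-\delta_1mD}$. Now \eqref{E:moment} follows from Lemma~\ref{L:red}$\,1^\circ$.

Apply \eqref{E:pretrace} to the characteristic function of $K_v\varpi^\mu K_v$. By \eqref{E:vol} and \eqref{E:sph},
\[
 n_E(v,\mu)\ll q^{|\mu|-mD}+(1+|\mu|)^cq^{|\mu|/2}\int q^{\sigma|\mu|/2}\,d\m_x^0 .
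\]
Since $0\le\sigma\le1$, the integrand is at most $q^{\sigma mD}\max(1,q^{|\mu|/2-mD})$. Hence
\begin{equation}\label{E:final}
 n_E(v,\mu)\ll(1+|\mu|)^c\,|\Aut E|\,\big(q^{|\mu|/2}+q^{|\mu|-mD}\big).
\end{equation}
Take $E$ trivial and sum over $|\mu|\le R$. This gives $1^\circ$.

\emph{Proof of $3^\circ$.} By strong approximation, we may pass to cusp forms on $G(F)\backslash G(\A)$. By \eqref{E:sph}, a spherical $\pi$ with $p(\pi)\ge p$ has $\sigma\ge t=1-2/p$. Take an orthonormal basis of the $K(N)$-invariant cusp forms belonging to such $\pi$. Bessel's inequality gives
\[
 \sum_\varphi|\varphi(x)|^2\le\m_x^0\{\sigma\ge t\}.
\]
The set of $x$ with $E_x\cong E$ has volume $V_N/|\Aut E|$ in $G(F)\backslash G(\A)$. Integrate over $x$, using Theorem~\ref{T:spec} and Lemma~\ref{L:red}. The number of the $\varphi$ is then $\ll_p m^rV_N^{1-t-\delta_1}$. So $3^\circ$ holds with $\delta=\delta_1/2$.

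\emph{Proof of $2^\circ$.} Put $K'=K_v(n)$. Let $T_\lambda$ be the characteristic function of $K'\varpi^\lambda K'$, normalized to have integral $1$. The Iwahori factorization of $K'$ gives $T_\lambda*T_\mu=T_{\lambda+\mu}$ for dominant $\lambda,\mu$ \cite[\S4.1]{Ca}. For each $i$ choose a coweight $\eta_i$ which is a positive multiple of $\omega_i^\vee$.

Let $\pi$ occur in the sum, and let $r_i$ be the spectral radius of $T_{\eta_i}$ on the finite-dimensional space $\pi^{K'}$. The group $K_v$ normalizes $K'$. So the coefficients of unit vectors of $\pi^{K'}$ are bounded on $K_v\varpi^\lambda K_v$ by the norm of $T_\lambda$. The dominant coweights form finitely many translates of the monoid generated by the $\eta_i$. If $r_i<q^{-|\eta_i|/p}$ for all $i$, then by \eqref{E:vol} these coefficients lie in $L^{p'}$ for some $p'<p$. As $\pi^{K'}$ generates $\pi$, this contradicts $p(\pi)\ge p$. Hence $r_i\ge q^{-|\eta_i|/p}$ for some $i$.

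Fix $i$, and let $\lambda$ be the largest multiple of $\eta_i$ with $|\lambda|\le mD$. For each $\pi$ belonging to this $i$, the Hilbert--Schmidt norm of $\pi(T_\lambda)$ is at least $q^{-|\lambda|/p}$.

Let $S_\lambda\in\cH_v$ be the normalized characteristic function of $K_v\varpi^\lambda K_v$. Then $0\le T_\lambda\le[K_v:K']^2S_\lambda$. The function $S_\lambda*S_\lambda^*$ is supported on types with $|\mu|\le2mD$. By \eqref{E:planch}, and \eqref{E:sph} with $\sigma=0$, its value at $\varpi^\mu$ is $\ll m^cq^{-|\lambda|-|\mu|/2}$.

Let $\varphi$ run over an orthonormal basis of cusp forms invariant under $K(N+nv)$. For bounded $E_x$, Bessel's inequality and \eqref{E:final} give
\[
 \sum_\varphi|T_\lambda\varphi(x)|^2\ll_n\sum_\mu(S_\lambda*S^*_\lambda)(\varpi^\mu)\,n_{E_x}(v,\mu)
 \ll m^cq^{-|\lambda|}\,|\Aut E_x| .
\]
The $T_\lambda\varphi$ are cusp forms of the same level. Integrating with the help of Lemma~\ref{L:red}, we obtain
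\[
 q^{-2|\lambda|/p}\sum_\pi m(\pi,N)\ll_nm^cq^{-|\lambda|}V_N,
\]
where $\pi$ runs over the representations belonging to $i$. Since $q^{|\lambda|}\asymp V_N$, summing over $i$ gives $2^\circ$.
\end{proof}

\section{Concluding remarks}\label{S:concl}

1) The motion of the Tyurin points is what removes the factor $C^m$. With fixed points the same count would give the conjectured exponents only up to an error $O(1/\log q)$. A moving point adds $1$ to the dimension of $H$, and by Lemma~\ref{L:place} a non-tempered form gains from it as much as the constant function does. This is the term $(1-t)k$ in the proof of Theorem~\ref{T:spec}.

2) Theorem~\ref{T:filt} is sharp. It is an equality, with $n=0$, when the $b_j$ are the weights of a coweight on $\g$. Theorems~\ref{T:codim} and~\ref{T:dim} hold in characteristic zero and in very good characteristic greater than $3$. Beyond this, Theorem~\ref{T:main} uses only that the characteristic exceeds $\ell$ and that $q$ is large in terms of $G$. We have not tried to optimize these bounds.

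3) We do not treat small characteristic, non-split groups, non-principal congruence subgroups, or multiplicities in the residual spectrum. The argument does not apply to number fields, where we have neither the dimension count nor Lemma~\ref{L:place}$\,1^\circ$.

\appendix

\section{Proof of Theorem~\ref{T:filt}}\label{A:filt}

\subsection{Reduction to a $B$-stable filtration}
Shift the $b_j$ so that $n=0$. Put $F_s=\operatorname{span}\{v^j:b_j\le s\}$, and for $v\ne0$ let $b(v)=\min\{s:v\in F_s\}$. Let
\[
 \mathfrak a_u=\{y\in\g:[y,F_s]\subset F_{s+u}\text{ for all }s\}.
\]
By invariance of the form, $\mathfrak a_u$ is the orthogonal complement of the span in \eqref{E:Phi}. So $\Phi=\sum_{u\ge0}\codim\mathfrak a_u$.

This is a $G$-invariant, lower semicontinuous function on a flag variety of the vector space $\g$. By Borel's fixed point theorem, every orbit closure contains a $B$-stable flag. We may therefore assume that all $F_s$ are $B$-stable.

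Take a Chevalley basis, with root vectors $e_\beta$ and coroots $h_\beta$. The $b_j$ are the numbers $b(e_\beta)$ together with the jumps $t_1,\dots,t_r$ of the filtration $\tor\cap F_s$. Each $\mathfrak a_u$ is $T$-stable and contains $\operatorname{Lie}B$. Hence
\[
 \Phi=\sum_{\beta>0}u_\beta,\qquad u_\beta=\min\{u\ge0:e_{-\beta}\in\mathfrak a_u\}.
\]
For $\tau\in[0,1]$ put
\[
 \Theta(x)=\tau x_++(1-\tau)x_-=\tau x+x_-=x_+-(1-\tau)x .
\]
It suffices to find $\tau$ with $\sum_j\Theta(b_j)\le\Phi$.

\subsection{Reduction to the Cartan subalgebra}
For $\beta>0$ define
\begin{align*}
 \lo(\beta)&=\min\{b(y):y\in\tor,\ \beta(y)\ne0\},&\hi(\beta)&=b(h_\beta),\\
 \Lo(\beta)&=\min_\alpha\lo(\alpha),&\Hi(\beta)&=\max_\alpha\hi(\alpha),
\end{align*}
where $\alpha$ runs over the simple roots in the support of $\beta$. Commuting $e_{-\beta}$ with $\tor$ and with $e_\beta$ gives
\[
 b(e_{-\beta})\le u_\beta+\lo(\beta),\qquad -b(e_\beta)\le u_\beta-\hi(\beta).
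\]
Each such $\alpha$ is joined to $\beta$ by a chain of roots with simple differences, and the structure constants along it are nonzero in $\kappa$. So $B$-stability gives $b(e_\beta)\le b(e_\alpha)\le\lo(\alpha)$ and $b(e_{-\beta})\ge b(e_{-\alpha})\ge\hi(\alpha)$. Consequently
\[
 \Theta(b(e_{-\beta}))+\Theta(b(e_\beta))\le u_\beta+\tau\lo(\beta)-(1-\tau)\hi(\beta)+\Lo(\beta)_++\Hi(\beta)_- .
\]
It remains to choose $\tau$ so that
\begin{equation}\label{E:rest}
 \sum_{\beta>0}\big(\tau\lo(\beta)-(1-\tau)\hi(\beta)+\Lo(\beta)_++\Hi(\beta)_-\big)+\sum_{i=1}^r\Theta(t_i)\le0 .
\end{equation}

For a subspace $A\subset\tor$ of dimension $a$, introduce three counts of positive roots $\beta$:
\begin{itemize}
\item $I_A$ counts those with $h_\beta\in A$;
\item $S_A$ counts those with $h_\alpha\in A$ for all simple $\alpha$ in the support of $\beta$;
\item $J_A$ counts those which do not vanish on $A$.
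\end{itemize}
Then $S_A\le I_A\le J_A$. Put
\[
 \psi(A)=\frac{I_A+S_A+a}{I_A+J_A+a}\in[0,1],\qquad\psi(0)=0 .
\]

For an integer $x$, we have $x_+=\#\{s\ge0:x>s\}$ and $x_-=\#\{s<0:x\le s\}$. Use this to write the left side of \eqref{E:rest} as a sum over $s\in\mathbb Z$.

Let $s\ge0$ and $A=(\tor\cap F_s)^\perp$. The conditions $\lo>s$, $\hi>s$, $\Lo>s$ hold for $I_A$, $J_A$, $S_A$ roots respectively, and $t_i>s$ for $a$ indices. So the $s$-th term is
\[
 \tau I_A-(1-\tau)J_A+S_A+\tau a=(I_A+J_A+a)(\psi(A)+\tau-1).
\]
Let $s<0$ and $A=\tor\cap F_s$. The conditions $\lo\le s$, $\hi\le s$, $\Hi\le s$ hold for $J_A$, $I_A$, $S_A$ roots, and $t_i\le s$ for $a$ indices. So the $s$-th term is
\[
 -\tau J_A+(1-\tau)I_A+S_A+(1-\tau)a=(I_A+J_A+a)(\psi(A)-\tau).
\]
Take $\tau=\max_{s<0}\psi(\tor\cap F_s)$. Every subspace of the first kind is orthogonal to every subspace of the second kind. So \eqref{E:rest} follows from the next lemma.

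\subsection{Orthogonal subspaces}
\begin{lemma}
If $A,A'\subset\tor$ are orthogonal, then $\psi(A)+\psi(A')\le1$.
\end{lemma}

\begin{proof}
Put $d_A=2I_A+a$ and $\vartheta(A)=(I_A+J_A+a)/D$. Since $J_A=|\Delta^+|-I_{A^\perp}$, we have
\[
 2D\,\vartheta(A)=D+d_A-d_{A^\perp}.
\]
So $\vartheta(A)+\vartheta(A^\perp)=1$. Clearly $\vartheta$ is monotone in $A$. Call $A$ \emph{good} if
\[
 \sqrt{d_A}+\sqrt{d_{A^\perp}}\le\sqrt D .
\]
This implies $d_A\le D\vartheta(A)^2$, and hence $\psi(A)\le\vartheta(A)$. If both $A$ and $A'$ are good, then $\psi(A)+\psi(A')\le\vartheta(A)+\vartheta(A^\perp)=1$.

We now find the subspaces which may fail to be good. Assume $0\ne A\ne\tor$. Let $\Psi$ and $\Psi'$ be the sets of roots whose coroots lie in $A$ and $A^\perp$. In very good characteristic, a set of roots has the same rank over $\kappa$ as over $\mathbb Q$ \cite[I.4]{SS}. So $\Psi,\Psi'$ are mutually orthogonal proper Levi subsystems, of ranks at most $a$ and $r-a$.

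Let $h$ be the Coxeter number of $\Delta$. Let $h_1,h_2$ be the largest Coxeter numbers of the components of $\Psi,\Psi'$, taken to be $0$ for an empty system. The number of roots of an irreducible system is its rank times its Coxeter number. Hence
\[
 d_A\le(h_1+1)a,\qquad d_{A^\perp}\le(h_2+1)(r-a),\qquad D=(h+1)r .
\]
By the Cauchy--Schwarz inequality, $A$ is good if $h_1+h_2<h$. This holds if $\Psi$ or $\Psi'$ is empty. Otherwise consider two components which realize $h_1$ and $h_2$.

\emph{Exceptional types.} A classical system of rank $j$ has Coxeter number at most $2j$. If both components are classical, then $h_1+h_2\le2r$, and $2r<h$ except in type $E_6$. In $E_6$ the bound $2j$ is attained only by $A_1$, so again $h_1+h_2<12$. A component $E_6$ or $E_7$ gives $h_1+h_2\le14$ inside $E_7$, and $h_1+h_2\le20$ inside $E_8$. So $A$ is good.

In the classical types we use the standard coordinates $e_i$. Two orthogonal irreducible subsystems involve disjoint sets of coordinates, except for the pair spanned by $e_i-e_j$ and $e_i+e_j$, where $h_1+h_2=4$.

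\emph{Type $D_n$, $n\ge4$.} A component on $s$ coordinates has Coxeter number at most $2s-2$. So $h_1+h_2\le2n-4<h$, and $A$ is good.

\emph{Type $A_{n-1}$.} Here $h_1+h_2<h$ unless $\Psi=A_{s-1}$ and $\Psi'=A_{s'-1}$ with $s+s'=n$. In that case, up to symmetry, $d_A=s^2$ and $d_{A^\perp}=s'^2-1$. Squaring shows that $s+\sqrt{s'^2-1}\le\sqrt{n^2-1}$. So $A$ is good.

\emph{Types $B_n$ and $C_n$, $n\ge3$.} A component on $s$ coordinates has Coxeter number at most $2s$, with equality only if it spans all these coordinates. So $A$ is good unless it is a coordinate subspace.

Let $A$ be a coordinate subspace with $0<a<n$, and put $b=n-a$. Then $I_A=a^2$ and $I_A+J_A+a=a(2n+1)$. Let the last simple root be proportional to $e_n$. We have $S_A\le a^2$, and $S_A\le a^2-a$ if $e_n\notin A$. Thus
\[
 \psi(A)\le\frac{2a+1}{2n+1},\qquad\text{and}\qquad\psi(A)\le\frac{2a}{2n+1}\ \text{ if }e_n\notin A .
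\]
If $A'$ is also a nonzero coordinate subspace, at most one of $A,A'$ contains $e_n$, and the lemma follows.

Otherwise $A'$ is good and is a proper subspace of $A^\perp$. It misses some $e_i\in A^\perp$, and one of $e_i\pm e_j$ for each other $e_j\in A^\perp$. So $I_{A'}\le I_{A^\perp}-b$. As $D=n(2n+1)$ and $D\vartheta(A^\perp)=b(2n+1)$, we get
\[
 \psi(A')\le\vartheta(A')\le\vartheta(A^\perp)-\frac bD=\frac{2b}{2n+1},
\]
and the lemma follows again.

\emph{Type $B_2$.} Only pairs of lines need to be checked. For a line, $\psi$ equals $3/5$ if it contains a simple coroot, $2/5$ if it contains another positive coroot, and $1/5$ otherwise. The two simple coroots are not orthogonal, so the sum is at most $1$.
\end{proof}

\section{Proof of Lemmas~\ref{L:amp}, \ref{L:place} and \ref{L:red}}\label{A:lemmas}

\subsection{Proof of Lemma~\ref{L:amp}}
Let $\eta_i$ be a coweight which is a positive multiple of $\omega_i^\vee$. Let $V$ be the irreducible representation of the dual group with highest weight $\eta_i$, and put $n=(\dim V)!$. Let $g_j\in\cH_w$ have as Satake transform the character of $\Lambda^jV$. Put
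\[
 f_{w,i}=\sum_{j=1}^{\dim V}(g_j^**g_j)^{n/j},\qquad\ell_i=2n\pa{2\rho}{\eta_i}.
\]
The transform $\hat f_{w,i}$ does not depend on $w$. It is a sum of characters with highest weights at most $n(\eta_i+\eta_i^*)$. The Satake transform is triangular, so $1^\circ$ follows.

The spectral radius of $s_w$ on $V$ is $q_w^{\pa{\nu(s_w)}{\eta_i}}$. By the classical bound for the roots of a polynomial, it is at most $2\max_j|\hat g_j(s_w)|^{1/j}$. For a $*$-character we therefore have
\[
 \hat f_{w,i}(s_w)=\sum_j|\hat g_j(s_w)|^{2n/j}\ge4^{-n}q_w^{2n\pa{\nu(s_w)}{\eta_i}}=4^{-n}q_w^{\sigma_i(s_w)\ell_i/2}.
\]

\subsection{Proof of Lemma~\ref{L:place}}
By Langlands' spectral decomposition \cite[Ch.~VI]{MW}, almost every $s$ comes from a discrete automorphic representation of a Levi subgroup. Every irreducible automorphic representation is a constituent of one induced from a cuspidal representation \cite[Prop.~2]{La}. So almost every $s$ is the collection of Satake parameters of a cuspidal representation $\pi$ of a Levi subgroup $M$, unramified outside $N$.

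Twist $\pi$ by a character which factors through the degrees of the rational characters of $M$. This multiplies each $s_w$ by $\zeta^{\deg w}$ for a fixed central $\zeta\in\hat M(\mathbb C)$. We can choose the twist so that the central character has finite order.

Fix an isomorphism $\iota\colon\overline{\mathbb Q}_l\to\mathbb C$. By \cite[Th\'eor\`eme~0.1]{VL}, the twisted representation has a semisimple Galois parameter with values in $\hat M(\overline{\mathbb Q}_l)$. It is unramified outside $N$, and the semisimple parts of its Frobenius elements are the Satake parameters.

Compose this parameter, untwisted by $\zeta$, with a representation $V_\lambda$ of the dual group of $G$. Each irreducible constituent is a constant twist of a local system with determinant of finite order. Such a local system is pure of weight $0$ \cite[Th\'eor\`eme~VII.6]{LL}. So the numbers $\log_{q_w}|z|$, where $z$ runs over the eigenvalues of $s_w$ on $V_\lambda$, do not depend on $w$. The largest of them is $\pa{\nu(s_w)}\lambda$. As $\lambda$ is any dominant coweight, $1^\circ$ follows. This argument is taken from \cite[\S11]{ST}.

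By strong approximation, the orthogonal complement of the constants has no $G(F_w)$-invariant vectors. For such a representation of a split group of rank at least two, in characteristic different from $2$, Oh's theorem \cite[Theorem~1.1]{Oh} applies. It bounds the coefficients of $K_w$-fixed unit vectors at $\varpi^\lambda$ by $(1+\pa\theta\lambda)\,q_w^{-\pa\theta\lambda/2}$. Note that $\pa\theta\lambda\ge\eta\pa{2\rho}\lambda$. Together with \eqref{E:vol}, \eqref{E:planch} and Lemma~\ref{L:amp}, this gives, almost everywhere,
\[
 q_w^{\sigma_i\ell_i/2}\le c\,\hat f_{w,i}(s_w)\le c'\,q_w^{(1-\eta)\ell_i/2},
\]
with $c'$ independent of $w$. By $1^\circ$, $\sigma_i$ is also independent of $w$. Letting $\deg w\to\infty$ proves $2^\circ$.

\subsection{Proof of Lemma~\ref{L:red}}
Let $b\in B(\A)$ represent a reduction with $\deg L_\alpha\ge-c_0$ for all simple $\alpha$. Let $U$ be the unipotent radical of $B$, and $\mathcal U=U(\A)\cap bKb^{-1}$. The group $U$ has a central filtration whose quotients are the root groups. On the quotient corresponding to $\beta$, the group $\mathcal U$ induces the adelic lattice of $L_\beta$.

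By induction along this filtration, $U(F)\backslash U(\A)/\mathcal U$ has at most $\prod_{\beta>0}q^{h^1(L_\beta)}=O(1)$ elements. There are $\ll(1+m)^r$ $T$-bundles with degrees in the allowed range. This bounds the number of bounded bundles. Next,
\[
 |\Aut E|\ge|U(F)\cap\mathcal U|\ge\frac{\vol\mathcal U}{\vol(U(F)\backslash U(\A))}=\prod_{\beta>0}q^{\chi(L_\beta)},
\]
while
\[
 a(E)\le r+\sum_{\beta\in\Delta}h^0(L_\beta)\le\sum_{\beta>0}\chi(L_\beta)+O(1).
\]
This proves $1^\circ$.

Suppose that $E_x$ is not bounded. Modulo $G(F)$ we can write $x=bu$, with $u\in K$ and $b$ as above, and then $\deg L_\alpha>2m$ for some simple $\alpha$. Let $U'$ be the unipotent radical of the corresponding maximal parabolic subgroup. For large $m$ and every root $\beta$ of $U'$ we have $\deg L_\beta(-N-nv)>2g-2$, so the first cohomology of this line bundle vanishes. The same induction gives
\[
 U'(\A)=U'(F)\,\big(U'(\A)\cap bK(N+nv)b^{-1}\big).
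\]
Since $K(N+nv)$ is normal in $K$, a form invariant under it is constant on $U'(\A)x$. Its value at $x$ is then its constant term, which vanishes for a cusp form. This proves $2^\circ$.

\end{document}
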